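\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{var}

\title{The exact friendliness of the best bisection of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M(G)$ be the largest $k$ such that $G$ has a bisection in which every vertex has at least $k$ more neighbours in its own part than in the other. Minzer, Sah and Sawhney showed, with computer assistance, that $M(\GG(n,1/2))=(\gamma+o(1))\sqrt n$ with high probability, where $\gamma\approx0.17566$. We prove that in fact $M(\GG(n,1/2))=\lfloor\gamma\sqrt n+o(1)\rfloor$ with high probability. We also find the exact order of the error term, and the limiting distribution inside the critical window. The proof needs no computer verification.
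\end{abstract}

\maketitle

\section{Introduction}

A \emph{bisection} splits the vertices of a graph into two parts as evenly as possible. The \emph{friendliness} of a vertex is then the number of neighbours it has in its own part minus the number it has in the other. We call a bisection \emph{$k$-friendly} if no vertex has friendliness below $k$, and we write $M(G)$ for the largest $k$ such that $G$ has a $k$-friendly bisection.

F\"uredi conjectured in 1988 that $\GG(n,1/2)$ typically has a bisection in which all but $o(n)$ vertices have positive friendliness. This was proved by Ferber, Kwan, Narayanan, Sah and Sawhney~\cite{FKNSS}, and two independent papers then went further. Dandi, Gamarnik and Zdeborov\'a~\cite{DGZ} found the largest constant $\gamma$ for which all but $o(n)$ vertices can be given friendliness $(\gamma-o(1))\sqrt n$; its value had appeared in the physics literature~\cite{TA}. Minzer, Sah and Sawhney~\cite{MSS} removed the exceptional vertices, showing that $M(G)=(\gamma+o(1))\sqrt n$ with high probability. Their isoperimetric theorem also confines $M(G)$ to an interval whose length has order $\sqrt{n/\log n}$. Both papers rely on numerical hypotheses that were checked by computer, and we know of no sharper estimate for $M(G)$.

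Here we determine $M(G)$ exactly. Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function, and let $r=\varphi/\Phi$. The function $\log(2\Phi(y))-r(y)^2/2$ is increasing, and we let $b\approx0.2783$ be its zero. Put
\[
a=r(b)\approx0.6296,\qquad h=a-b,\qquad \gamma=h/2\approx0.17566,\qquad t_n=\gamma\sqrt n-\frac{\log n}{4a\sqrt n}.
\]

\begin{theorem}\label{thm:main}
Let $\omega_n\to\infty$. With high probability, $G\sim\GG(n,1/2)$ satisfies
\[
\left\lfloor t_n-\frac{\omega_n}{\sqrt n}\right\rfloor\le M(G)\le\left\lfloor t_n+\frac{\omega_n}{\sqrt n}\right\rfloor .
\]
\end{theorem}

Thus $M(G)$ is concentrated on two consecutive values, and it equals $\lfloor\gamma\sqrt n\rfloor$ with high probability once a set of $n$ of density zero is excluded. Our second result describes what happens between the two values. Let $Z_k$ be the number of $k$-friendly bisections of $\GG(n,1/2)$. Put $c=a(a+b)\approx0.5716$, and let $\Lambda$ be the lognormal random variable with $\log\Lambda\sim N(-\varsigma^2/2,\varsigma^2)$, where
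\[
\varsigma^2=-a^2-(2a^2-c)^2-\log(1-c)-\tfrac12\log\big((1+c)^2-4a^2\big)\approx0.464 .
\]

\begin{theorem}\label{thm:law}
If $k=\gamma\sqrt n+O(1)$ is an integer, then $\E Z_k\asymp\exp(2a\sqrt n\,(t_n-k))$, and the following hold.
\begin{enumerate}
\item If $\E Z_k\to\infty$, then $Z_k/\E Z_k$ converges in distribution to $\Lambda$.
\item If $\E Z_k\to\lambda\in(0,\infty)$, then $Z_k$ converges in distribution to a Poisson variable with random mean $\lambda\Lambda$.
\end{enumerate}
Consequently, uniformly over all integers $k$,
\begin{equation}\label{eq:law}
\Pr(M(G)\ge k)=1-\E\exp(-\Lambda\,\E Z_k)+o(1).
\end{equation}
\end{theorem}

Since $t_n\to\infty$ in steps of order $n^{-1/2}$, this shows that Theorem~\ref{thm:main} is best possible. For infinitely many $n$ each of two values has probability bounded away from zero, and $\omega_n$ cannot be replaced by a constant. Our methods are non-constructive and use the symmetry of the density $1/2$; we do not treat other densities.

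\subsection*{Cycles and parities}
In~\cite{MSS}, the second moment method gives a solution with probability bounded away from zero, and isoperimetry raises this probability at the price of some friendliness. To avoid that price, we identify every source of fluctuation in $Z_k$. There are two: the signed counts of short cycles, and the number of vertices of odd degree. We cancel the second by a weight, and show that the first accounts for all the remaining variance.

This is a form of small subgraph conditioning~\cite{RW,J95}. Signed cycles were used in this way for spin glasses by Aizenman, Lebowitz and Ruelle~\cite{ALR} and for the symmetric perceptron by Abbe, Li and Sly~\cite{ALS}. Sah and Sawhney~\cite{SS} proved a formula like \eqref{eq:law} for the perceptron, where the constraints are independent and can be added one at a time. Our constraints are dependent, and we obtain the Poisson law from a Stein--Chen identity~\cite{BHJ} for the operation of toggling one edge.

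As in~\cite{MSS,MWW}, we compute moments by graph enumeration, viewing a degree sequence as a mixture of independent binomials~\cite{MW97}. The exponential rate of the second moment is the function studied in~\cite{GL,DGZ,MSS}, and the idea of exploiting its concavity is due to Gamarnik and Li~\cite{GL}. We prove the inequality that we need for this function by hand.

\subsection*{Notation}
The vertex set is $\{1,\dots,n\}$, and limits may be taken along any subsequence of $n$. We write $f\asymp g$ if $f=O(g)$ and $g=O(f)$. The probability that $N$ independent uniform signs sum to $x$ is $p_N(x)$. The mean and variance of the entries of a vector $x$ are $\bar x$ and $\var(x)$. Finally, $\nu=1-c$.

\subsection*{Organisation}
Section~\ref{sec:overview} states four lemmas and derives both theorems from them. The two lemmas about a single bisection are proved in Section~\ref{sec:one}, the second moment is computed in Section~\ref{sec:two}, and the Poisson limit is established in Section~\ref{sec:poisson}. Appendix~\ref{app} proves the Gaussian inequality.

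\section{Proof overview}\label{sec:overview}

From now on $k=\gamma\sqrt n+O(1)$ is an integer, $Z=Z_k$ and $\lambda_n=\E Z$. Let $J$ be the symmetric matrix with zero diagonal that has $J_{uv}=1$ on edges of $G$ and $J_{uv}=-1$ on non-edges. Represent each bisection by one vector $\sigma\in\{\pm1\}^n$ with $\sum_v\sigma_v=\iota$, where $\iota\in\{0,1\}$ is the parity of $n$. Put
\[
x_v(\sigma)=\sum_u\sigma_u\sigma_vJ_{uv},\qquad \theta_v=2k+1-\iota\sigma_v=h\sqrt n+O(1),\qquad j_v(\sigma)=\frac{x_v(\sigma)-\theta_v}2 .
\]
The \emph{slack} $j_v(\sigma)$ is the friendliness of $v$ minus $k$. The matrix $(\sigma_u\sigma_vJ_{uv})$ has the same law as $J$, so $x(\sigma)$ is distributed as the vector of row sums of $J$.

We call $\sigma$ a \emph{solution} if all its slacks are non-negative, and a \emph{near-solution} if one slack is $-1$ and the rest are non-negative. Let $Z^-$ count the near-solutions, and let $\cT_\sigma=\{v:j_v(\sigma)=0\}$. We call $\sigma$ \emph{regular} if $\max_v|x_v(\sigma)|\le2\sqrt n\log n$ and $\sum_vx_v(\sigma)^2\le3n^2$.

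The sign $\pi_v=(-1)^{j_v(\sigma)}=(-1)^{\deg(v)-k}$ does not depend on $\sigma$. For $K\in[0,1]$, define
\[
U=\prod_v\Big(1-\frac{a\pi_v}{\sqrt n}\Big),\qquad Z(K)=\sum_\sigma\prod_v\Big(\one(j_v(\sigma)\ge0)+\frac K{\sqrt n}\one(j_v(\sigma)=-1)\Big).
\]
Thus $Z(K)$ is a polynomial in $K$ beginning $Z+KZ^-/\sqrt n$. Let $W_K(\sigma)$ be the contribution of $\sigma$ to $UZ(K)$ if $\sigma$ is regular, and zero otherwise. Put $L_K=\sum_\sigma W_K(\sigma)$.

\begin{lemma}\label{lem:first}
We have $\lambda_n\asymp\exp(2a\sqrt n\,(t_n-k))$. For fixed $p\in\mathbb R$ and $K\in[0,1]$,
\[
\E[U^pZ(K)]=(1+o(1))\exp\big(2aK+a^2p(p-3)/2\big)\lambda_n .
\]
For fixed $\eta>0$, the bisections that are irregular or have $\big||\cT_\sigma|-2a\sqrt n\big|>\eta\sqrt n$ contribute only $n^{-\omega(1)}\lambda_n$ to this expectation.
\end{lemma}

In particular $\E L_K=(1+o(1))e^{2aK-a^2}\lambda_n$. Next, put
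\[
\mu_\ell=(a+i\sqrt{ab})^\ell+(a-i\sqrt{ab})^\ell,\qquad \Pi=\exp\Big(\sum_{\ell\ge3}\frac{\mu_\ell^2}{2\ell}\Big).
\]
Since $|a+i\sqrt{ab}|^2=c<1$, summing the logarithmic series gives
\begin{equation}\label{eq:Pi}
\Pi=\frac{\exp(-2a^2-(2a^2-c)^2)}{(1-c)\sqrt{(1+c)^2-4a^2}},\qquad\text{so that}\qquad\varsigma^2=a^2+\log\Pi .
\end{equation}
If $H\subseteq K_n$ is a union of vertex-disjoint cycles, let $\chi_H=\prod_{uv\in H}J_{uv}$, and let $\mu_H$ be the product of $\mu_\ell$ over the lengths of these cycles.

\begin{lemma}\label{lem:cycles}
For fixed $K$, and uniformly over such $H$ of bounded size,
\[
\E[\chi_HL_K]=n^{-e(H)/2}(\mu_H+o(1))\,\E L_K .
\]
\end{lemma}

\begin{lemma}\label{lem:second}
For fixed $K,K'\in[0,1]$,
\[
\sum_{\sigma\ne\tau}\E[W_K(\sigma)W_{K'}(\tau)]=(\Pi+o(1))\,\E L_K\,\E L_{K'} .
\]
Moreover, for $j\in\{-1,0\}$,
\begin{equation}\label{eq:marked}
\sum_{\sigma\ne\tau}\E\big[W_1(\sigma)W_0(\tau)\,|\{v\in\cT_\tau:j_v(\sigma)=j\}|\big]=O(n^{j/2}\lambda_n^2).
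\end{equation}
\end{lemma}

We combine these lemmas with a special case of a theorem of Janson~\cite{J94}; see also~\cite[Section~6.4]{JLR}. Below, $\mathrm{He}_m$ is the monic Hermite polynomial.

\begin{theorem}\label{thm:janson}
Let $g_3,g_4,\dots$ be independent standard Gaussians. Given a finitely supported sequence $(m_\ell)_{\ell\ge3}$, sum $\chi_H$ over all vertex-disjoint unions $H$ of cycles with $m_\ell$ cycles of length $\ell$, and divide by $\prod_\ell(n^\ell/2\ell)^{m_\ell/2}$. These variables converge jointly in distribution to $\prod_\ell\mathrm{He}_{m_\ell}(g_\ell)/m_\ell!$. \qed
\end{theorem}

To \emph{toggle} a pair $uv$ is to change the sign of $J_{uv}$.

\begin{proposition}\label{prop:L2}
There are random variables $\Lambda_n=\Lambda_n(G)$, converging in distribution to $\Lambda$, with the following properties.
\begin{enumerate}
\item The largest change in $\Lambda_n$ caused by toggling one pair tends to zero in probability.
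\item If $\lambda_n\to\infty$, then $Z/\lambda_n-\Lambda_n\to0$ in probability.
\item If $\lambda_n\to\lambda\in(0,\infty)$, then $Z^-/(2a\sqrt n)-\lambda\Lambda_n\to0$ in probability, and both $Z$ and $Z^-/\sqrt n$ are uniformly integrable.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma_D=\sum_H\mu_Hn^{-e(H)/2}\chi_H$, summed over the vertex-disjoint unions of cycles with at most $D$ edges, including the empty one. The $\chi_H$ are orthonormal. So for fixed $D$ we have $\E\Gamma_D^2\to\Pi_D$, where $\Pi_D\uparrow\Pi$ as $D\to\infty$, and Lemma~\ref{lem:cycles} gives $\E[\Gamma_DL_K]=(\Pi_D+o(1))\E L_K$. By Theorem~\ref{thm:janson}, $\Gamma_D$ converges in distribution to a truncation of the Hermite expansion of
\[
\exp\Big(\sum_{\ell\ge3}\Big(\frac{\mu_\ell g_\ell}{\sqrt{2\ell}}-\frac{\mu_\ell^2}{4\ell}\Big)\Big).
\]
Deleting the terms that involve vertex $n$ changes $\Gamma_D$ by $o(1)$ in $L^2$. Given the graph on the other vertices, $\pi_1,\dots,\pi_{n-1}$ are independent uniform signs. Hence $n^{-1/2}\sum_v\pi_v$ is asymptotically a standard Gaussian independent of $\Gamma_D$.

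The change in $\Gamma_D$ caused by toggling a given pair is a polynomial of degree at most $D$ with second moment $O(n^{-2})$. By Bonami's lemma~\cite[Chapter~9]{OD} its fourth moment is $O(n^{-4})$, so the largest of these changes tends to zero in probability.

Now let $\Gamma=\Gamma_{D}$, where $D\to\infty$ slowly enough to preserve these statements, and put
\[
\Lambda_n=e^{-a^2}U^{-1}\Gamma=(1+o(1))\exp\Big(\frac a{\sqrt n}\sum_v\pi_v-\frac{a^2}2\Big)\Gamma .
\]
By \eqref{eq:Pi}, $\Lambda_n$ converges in distribution to $\Lambda$. A toggle multiplies $U$ by $1+O(n^{-1/2})$, so (1) holds.

Lemma~\ref{lem:first} gives $\sum_\sigma\E W_0(\sigma)^2=O(\lambda_n)$. If $\lambda_n\to\infty$, then Lemma~\ref{lem:second} yields
\[
\E(L_0/\E L_0-\Gamma)^2=\Pi-2\Pi+\Pi+o(1)=o(1).
\]
Irregular solutions are negligible, so (2) follows.

Suppose that $\lambda_n\to\lambda\in(0,\infty)$. This time we use
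\[
\sum_\sigma\E(W_K(\sigma)-W_0(\sigma))^2\le n^{-1/2}\,\E[U^2Z(K)]=o(1).
\]
The same expansion shows that $L_K-L_0-(\E L_K-\E L_0)\Gamma\to0$ in $L^2$. Therefore
\begin{equation}\label{eq:ZK}
Z(K)-Z-\lambda(e^{2aK}-1)\Lambda_n\to0\quad\text{in probability}.
\end{equation}
The polynomial $\E Z(K)$ has non-negative coefficients and converges to $\lambda e^{2aK}$ on $[0,1]$, so its coefficients converge. Thus $\E Z^-/\sqrt n\to2a\lambda$, and the non-negative remainder $Z(K)-Z-KZ^-/\sqrt n$ has mean $O(K^2)+o(1)$. Dividing \eqref{eq:ZK} by $K$ and letting $K\to0$ gives $Z^-/(2a\sqrt n)-\lambda\Lambda_n\to0$ in probability. The means converge to the mean of the limit, so $Z^-/\sqrt n$ is uniformly integrable.

Finally, $Z\le\delta U^{-1}Z+\delta^{-1}UZ$ for every $\delta>0$. Here $\E[U^{-1}Z]=O(1)$, $\E|UZ-L_0|=o(1)$ and $\E L_0^2=O(1)$. So $Z$ is uniformly integrable too.
\end{proof}

The last ingredient is a recurrence for the law of $Z$.

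\begin{lemma}\label{lem:stein}
Suppose that $\lambda_n\to\lambda\in(0,\infty)$. For every integer $z\ge0$ and every bounded Lipschitz function $g$,
\[
(z+1)\,\E[\one(Z=z+1)g(\Lambda_n)]=\E\Big[\frac{Z^-}{2a\sqrt n}\one(Z=z)g(\Lambda_n)\Big]+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:law}]
Lemma~\ref{lem:first} gives the order of $\E Z_k$, and Proposition~\ref{prop:L2} gives part (1) of Theorem~\ref{thm:law}. For part (2), let $(Z_\infty,\Lambda)$ be a subsequential limit in distribution of $(Z,\Lambda_n)$. By Lemma~\ref{lem:stein} and Proposition~\ref{prop:L2}(3),
\[
(z+1)\,\Pr(Z_\infty=z+1\mid\Lambda)=\lambda\Lambda\,\Pr(Z_\infty=z\mid\Lambda)\qquad\text{for all }z\ge0.
\]
So, given $\Lambda$, the variable $Z_\infty$ is Poisson with mean $\lambda\Lambda$.

For $|k-t_n|\le2$, equation \eqref{eq:law} follows by passing to subsequences on which $\E Z_k$ converges in $[0,\infty]$; when the limit is zero we use Markov's inequality. Other values of $k$ follow by monotonicity. For Theorem~\ref{thm:main} we may assume that $\omega_n\le\sqrt n$. Then $\E Z_k\to\infty$ for $k=\lfloor t_n-\omega_n/\sqrt n\rfloor$ and $\E Z_k\to0$ for $k=\lfloor t_n+\omega_n/\sqrt n\rfloor+1$, so \eqref{eq:law} finishes the proof.
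\end{proof}

\subsection{Overview of the proofs of the key lemmas}
When $J$ is weighted towards one bisection being a solution, the row sums behave like independent Gaussians of mean $a\sqrt n$ and variance $n$, each conditioned to exceed $h\sqrt n$. Lemmas~\ref{lem:first} and~\ref{lem:cycles} come from this description. Lemma~\ref{lem:second} is proved by Laplace's method, with each vertex's contribution computed to within $o(1/n)$. The factor $U$ removes exactly one term of order $1/n$ from that contribution. Lemma~\ref{lem:stein} counts in two ways the toggles that turn a solution into a near-solution.

\section{A single bisection}\label{sec:one}

We use the enumeration theorems of McKay and Wormald~\cite{MW90} (see also~\cite[Theorem~3]{McK}) and of Canfield, Greenhill and McKay~\cite[Theorem~1]{CGM}. We state them for sign matrices. In the first, the factor $(\rho^\rho(1-\rho)^{1-\rho})^{\binom s2}$ of the original formula has been expanded about the edge density $\rho=1/2$.

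\begin{theorem}\label{thm:enum}
The following hold uniformly for vectors with entries at most $\sqrt s\log^2s$ in absolute value.
\begin{enumerate}
\item Suppose that $\bar x=O(\sqrt s)$. A uniformly random symmetric $s\times s$ sign matrix with zero diagonal has row sums $x$ with probability
\[
(\sqrt2+o(1))\exp\Big(\frac14-\frac{\var(x)^2}{4s^2}+\frac{\bar x^4}{24s^2}+\frac{(\sum_vx_v)^2}{4s(s-1)}\Big)\prod_vp_{s-1}(x_v)
\]
if $\sum_vx_v\equiv s(s-1)\pmod4$, and with probability zero otherwise.
\item Suppose that $t\asymp s$. A uniformly random $s\times t$ sign matrix has row sums $y'$ and column sums $y''$, with common total $y$, with probability
\[
\frac{1+o(1)}{p_{st}(y)}\exp\Big(-\frac12\Big(1-\frac{\var(y')}t\Big)\Big(1-\frac{\var(y'')}s\Big)\Big)\prod_vp_t(y'_v)\prod_vp_s(y''_v). \tag*{\qed}
\]
\end{enumerate}
\end{theorem}

The unbounded term in (1) is linearised by the identity
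\begin{equation}\label{eq:HS}
\exp\Big(\frac{\xi^2}{4s(s-1)}\Big)=\sqrt{\frac{s(s-1)}\pi}\int_{\mathbb R}e^{-s(s-1)\theta^2+\theta\xi}\,d\theta .
\end{equation}

Call functions $w_1,\dots,w_n$ \emph{admissible} if, for some constant $C$, we have $0\le w_v\le C$, $w_v(x)=0$ for $x\le h\sqrt n-C$, and $|w_v(x)-1|\le C/\sqrt n$ for $x\ge h\sqrt n+C$. Put
\[
\psi_v(\alpha)=\log\sum_xp_{n-1}(x)w_v(x)e^{\alpha x/\sqrt n},
\]
and let $\Pr_\alpha$ be the product measure whose $v$th marginal is proportional to the summand. By the central limit theorem, $\psi_v$ converges locally uniformly, with all its derivatives, to
\[
\psi(\alpha)=\alpha^2/2+\log\Phi(\alpha-h).
\]
We have $\psi'(a)=2a$ and $\psi''(a)=\nu$. The function $\psi(\alpha)-\alpha^2$ is strictly concave, and its maximum is $-\log2$, attained at $a$.

\begin{lemma}\label{lem:mixture}
Let $x$ be the vector of row sums of $J$, let $w_1,\dots,w_n$ be admissible, and let $Q$ be the law of $x$ reweighted by $\prod_vw_v(x_v)$.
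\begin{enumerate}
\item With $C_0=(1+c)^{-1/2}\exp(1/4-\nu^2/4+2a^4/3)$, we have
\[
\E\prod_vw_v(x_v)=(C_0+o(1))\exp\max_\alpha\Big(\sum_v\psi_v(\alpha)-(n-1)\alpha^2\Big)=2^{-n+o(n)} .
\]
\item There is $\delta_n\to0$ such that every function $F$ with values in $[0,1]$ satisfies
\[
\E_QF\le O(1)\sup_{|\alpha-a|\le\delta_n}\E_\alpha F+n^{-\omega(1)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the event that $\max_v|x_v|\le2\sqrt n\log n$ and $|\bar x|\le C'\sqrt n$, for a large constant $C'$. By Theorem~\ref{thm:enum} and \eqref{eq:HS},
\[
\E\Big[F\one_{\mathcal G}\prod_vw_v(x_v)\Big]=(1+o(1))\sqrt{\frac{2n}\pi}\int e^{\sum_v\psi_v(\alpha)-(n-1)\alpha^2}\,\E_\alpha\Big[F\one_{\mathcal G\cap\mathcal P}\,e^{\frac14-\frac{\var(x)^2}{4n^2}+\frac{\bar x^4}{24n^2}}\Big]d\alpha,
\]
where $\mathcal P$ is the congruence condition. The last exponential is bounded on $\mathcal G$. For $\alpha=a+o(1)$ we have $\Pr_\alpha(\mathcal G\cap\mathcal P)\to1/2$, while $\bar x/\sqrt n\to2a$ and $\var(x)/n\to\nu$ in probability. Also $\psi_v(\alpha)\le\alpha^2/2+O(1)$ for all $\alpha$, and $\psi''(a)-2=-(1+c)$. Laplace's method now gives both claims with everything restricted to $\mathcal G$.

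It remains to show that $Q(\mathcal G^c)=n^{-\omega(1)}$. By Hoeffding's inequality, $|\bar x|>C'\sqrt n$ has probability at most $2e^{-C'^2n/4}$, which is negligible for large $C'$ even after reweighting. So it suffices to bound $Q(|x_u-x_v|>\sqrt n\log n)$ for fixed $u$ and $v$.

Condition on $J_{uz}+J_{vz}$ for every $z\ne u,v$, and on all entries of $J$ not involved in these sums. This fixes $x_u+x_v$ and all other row sums, while $x_u-x_v$ is a sum of at most $n$ independent uniform terms $\pm2$. If some outcome with $|x_u-x_v|>\sqrt n\log n$ has positive weight, then every outcome with $|x_u-x_v|\le\frac12\sqrt n\log n$ has $w_u(x_u)w_v(x_v)\ge1/2$. The required bound therefore follows from Hoeffding's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
Fix $\sigma$, write $j=(x-\theta_v)/2$, and apply Lemma~\ref{lem:mixture} to
\begin{equation}\label{eq:w}
w_v(x)=\Big(1-\frac{a(-1)^j}{\sqrt n}\Big)^p\Big(\one(j\ge0)+\frac K{\sqrt n}\one(j=-1)\Big).
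\end{equation}
First let $p=K=0$. Stirling's formula gives
\[
p_N(x)=\frac2{\sqrt N}\,\varphi\Big(\frac x{\sqrt N}\Big)\Big(1+O\Big(\frac{1+x^4/N^2}N\Big)\Big)
\]
for $|x|\le N^{3/5}$ of the right parity. The midpoint rule then shows that, for bounded $\alpha$,
\[
\psi_v(\alpha)=\alpha^2/2+\log\Phi\big(\alpha-(2k-\iota\sigma_v)/\sqrt n\big)+O(1/n).
\]
The terms $\iota\sigma_v$ cancel to first order when we sum over $v$. The function $y\mapsto\max_\alpha(\log\Phi(\alpha-y)-\alpha^2/2)$ is smooth, with value $-\log2$ and derivative $-a$ at $h$. So $\sigma$ is a solution with probability $\asymp2^{-n}\exp(-2a\sqrt n\,(k-\gamma\sqrt n))$. There are $\asymp2^n/\sqrt n$ bisections, and the first claim follows.

Still with $p=K=0$, the same local estimate gives
\begin{equation}\label{eq:alt}
\Pr_\alpha(j=0)=\frac{2r(\alpha-h)+o(1)}{\sqrt n},\qquad\E_\alpha(-1)^j=\frac{r(\alpha-h)+o(1)}{\sqrt n}.
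\end{equation}
Passing to general $p$ and $K$ therefore increases $\psi_v(\alpha)$ by
\begin{equation}\label{eq:shift}
\frac1n\Big((2K-pa)\,r(\alpha-h)+\frac{p(p-1)}2a^2+o(1)\Big).
\end{equation}
Since $r(a-h)=a$, this gives the second claim. The third follows from Lemma~\ref{lem:mixture}(2) and Bernstein's inequality under $\Pr_\alpha$, using $\E_\alpha x_v^2/n\to\nu+4a^2<3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cycles}]
By Lemma~\ref{lem:first} we may ignore regularity. Fix $\sigma$, and let $w_v$ be given by \eqref{eq:w} with $p=1$. Multiplying each $J_{uv}$ by $\sigma_u\sigma_v$ does not change $\chi_H$, so we may take $x$ to be the vector of row sums of $J$. Let $\ell=e(H)=|V(H)|$, let $O$ be the set of vertices outside $H$, and let $Q'$ be the law of $J$ reweighted by $\prod_{v\in O}w_v(x_v)$. It suffices to prove that
\begin{equation}\label{eq:cyc}
\E_{Q'}\Big[\chi_H\prod_{u\in V(H)}w_u(x_u)\Big]=n^{-\ell/2}\big(\Phi(b)^\ell\mu_H+o(1)\big),\qquad \E_{Q'}\prod_{u\in V(H)}w_u(x_u)\to\Phi(b)^\ell.
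\end{equation}

For $v\in O$, let $y_v$ be its row sum within $O$, and let $\xi^v=(J_{uv})_{u\in V(H)}$. Under $Q'$, the matrix $J[O]$ is reweighted by $\prod_vw^*_v(y_v)$, where $w^*_v(y)$ is the average of $w_v(y+\sum_u\xi_u)$ over $\xi\in\{\pm1\}^\ell$. These weights are admissible. Given $J[O]$, the columns $\xi^v$ are independent, with densities proportional to $w_v(y_v+\sum_u\xi_u)$. The entries within $V(H)$ are uniform and independent of everything else.

If $y_v\ge h\sqrt n+C$ for a suitable constant $C$, then $\xi^v$ has density $1+O(n^{-1/2})$. We may then sample it from the uniform law with probability $1-O(n^{-1/2})$, and from some other law otherwise. Call $v$ \emph{special} unless its column is sampled uniformly in this way, and let $D_u=\sum_{v\text{ special}}\xi^v_u$.

Suppose for the moment that $y$ is drawn from the measure $\Pr_\alpha$ associated with the weights $w_v^*$, where $\alpha=a+o(1)$. Then vertices are special independently, each with probability $O(n^{-1/2})$. The $n-1$ signs in row $v$ carry the exchangeable weight $w_v(x_v)e^{\alpha x_v/\sqrt n}$, multiplied by $e^{-\alpha\sum_u\xi^v_u/\sqrt n}$ (here $\alpha$ is rescaled by a factor $1+o(1)$). Hence
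\[
\E\xi_u^v=\frac{\psi'(\alpha)-\alpha+o(1)}{\sqrt n}=\frac{a+o(1)}{\sqrt n}.
\]
Uniform columns have mean zero, so $D_u$ has mean $(a+o(1))\sqrt n$ and variance $O(\sqrt n)$. By Lemma~\ref{lem:mixture}(2), it follows that under $Q'$ we have $D_u/\sqrt n\to a$ in probability, and there are at most $n^{2/3}$ special vertices with probability $1-n^{-\omega(1)}$.

Condition on $J[O]$, on a set of at most $n^{2/3}$ special vertices, and on their columns. Then $x_u=D_u+B_u+i_u$. Here the $B_u$ are independent sums of $N=n-o(n)$ uniform signs, and $i_u$ is the row sum within $V(H)$. Put $g_u(i)=\E w_u(D_u+B_u+i)$, and write $\nabla g(i)=(g(i+1)-g(i-1))/2$. We have
\[
\nabla p_N(x)=-\frac{x}{N+1}\,p_{N+1}(x),\qquad\nabla^2p_N(x)=\frac{x^2-N-2}{(N+1)(N+2)}\,p_{N+2}(x).
\]
So summation by parts and the central limit theorem give, for $d\le2$ and bounded $i$,
\[
\nabla^dg_u(i)=n^{-d/2}\big(\Phi^{(d)}(D_u/\sqrt n-h)+o(1)\big),
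\]
uniformly in $D_u$.

Averaging against $J_{uv}$ takes half the difference between the values at $J_{uv}=\pm1$. By the product rule, this applies $\nabla$ to one of $g_u,g_v$, averages the two unit shifts of the other, and sums over the two choices. The first expectation in \eqref{eq:cyc} is therefore $n^{-\ell/2}$ times
\[
o(1)+\sum_{\text{orientations of }H}\ \prod_{u\in V(H)}\Phi^{(\mathrm{indeg}(u))}(b),
\]
and the second tends to $\Phi(b)^\ell$. Now $\Phi'(b)/\Phi(b)=a$ and $\Phi''(b)/\Phi(b)=-ab$. After division by $\Phi(b)^\ell$, a cycle of length $m$ thus contributes the trace of $\left(\begin{smallmatrix}a&-ab\\1&a\end{smallmatrix}\right)^m$, which is $\mu_m$.
\end{proof}

\section{Pairs of bisections}\label{sec:two}

This section proves Lemma~\ref{lem:second}. Fix distinct bisections $\sigma$ and $\tau$. Let $w_v$ and $\tilde w_v$ be the weights \eqref{eq:w}, with $p=1$, for $(\sigma,K)$ and $(\tau,K')$ respectively. Let $S$ be the set where $\sigma$ and $\tau$ agree, let $T$ be its complement, and put $s=|S|$, $t=|T|$ and $q=(s-t)/n$. Each of $\sigma,\tau$ has sum $O(1)$ on each of $S,T$. When $n$ is even, replacing $\tau$ by $-\tau$ only exchanges $S$ and $T$, so we may average over both representatives.

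Let $X_v$ be the sum of $\sigma_u\sigma_vJ_{uv}$ over the $u$ in the same set ($S$ or $T$) as $v$, and let $Y_v$ be the sum over the other set. Then
\[
x_v(\sigma)=X_v+Y_v,\qquad x_v(\tau)=X_v-Y_v.
\]
The vectors $X_S$, $X_T$ and $Y$ are independent, and their laws are those in Theorem~\ref{thm:enum}. For $\alpha=(\alpha_S,\alpha_T)$ and $v\in S$, define
\[
m_v=\sum_{X,Y}p_{s-1}(X)p_t(Y)w_v(X+Y)\tilde w_v(X-Y)e^{2\alpha_SX/\sqrt n},\qquad
\cE_S=\sum_{v\in S}\log m_v-\frac{4s(s-1)}n\alpha_S^2,
\]
and make the symmetric definitions for $T$. In this section, $\Pr_\alpha$ makes the pairs $(X_v,Y_v)$ independent, with laws proportional to the summands in $m_v$. If $s,t\asymp n$, then Theorem~\ref{thm:enum} and \eqref{eq:HS} give
\begin{equation}\label{eq:pair}
\E[W_K(\sigma)W_{K'}(\tau)]=(1+o(1))\frac{2n(1-q^2)}\pi\iint e^{\cE_S+\cE_T}\sum_y\Xi_y\,d\alpha_S\,d\alpha_T,
\end{equation}
where
\[
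\Xi_y=\frac1{p_{st}(y)}\,\E_\alpha\Big[e^{\mathcal R}\one_{\mathcal A}\one\Big(\sum_{v\in S}Y_v=\sum_{v\in T}Y_v=y\Big)\Big].
\]
Here $\mathcal A$ is the event that $\sigma$ and $\tau$ are regular and that $X_S$ and $X_T$ satisfy their congruence conditions, and
\[
\mathcal R=\frac12-\frac{\var(X_S)^2}{4s^2}-\frac{\var(X_T)^2}{4t^2}+\frac{\bar X_S^4}{24s^2}+\frac{\bar X_T^4}{24t^2}-\frac12\Big(1-\frac{\var(Y_S)}t\Big)\Big(1-\frac{\var(Y_T)}s\Big).
\]
Regularity ensures that $\mathcal R=O(1)$ and $y=O(n^{3/2})$. In this range,
\begin{equation}\label{eq:pst}
1/p_{st}(y)=O(n)\,e^{y^2/(2st)} .
\end{equation}

\subsection{Discarding correlated pairs}
Let $P_\rho(y)$ be the probability that two standard Gaussians with correlation $\rho$ are both at most $y$. Put
\[
\Psi_\rho(\alpha)=-\frac{\alpha^2}2+\frac{1+\rho}2\log P_\rho(\alpha-h),\qquad I(q)=\sum_\pm\frac{1\pm q}2\log(1\pm q).
\]
The following inequality is proved in Appendix~\ref{app}.

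\begin{lemma}\label{lem:ineq}
For $|q|<1$ and $\alpha,\alpha'\in\mathbb R$, we have $2\log2-I(q)+\Psi_q(\alpha)+\Psi_{-q}(\alpha')\le0$, with equality only at $(q,\alpha,\alpha')=(0,a,a)$.
\end{lemma}

Since $\lambda_n=e^{O(\sqrt n)}$, we may discard any terms whose total over all pairs is $e^{-\Omega(n)}$. For this purpose we may replace $w_v(X+Y)\tilde w_v(X-Y)$ by $\one(X\ge2k-2+|Y|)$, at the cost of an overall factor $e^{O(\sqrt n)}$.

Suppose first that $1\le t\le\delta_1n$ for a small constant $\delta_1$; the case of small $s$ is the same. By Hoeffding's inequality, $\sum_{v\in T}X_v\ge t(2k-2)$ has probability at most $e^{-(k-1)^2}=e^{-\gamma^2n+o(n)}$. Independently, Lemma~\ref{lem:mixture} shows that $X_v\ge2k-2$ holds for all $v\in S$ with probability at most $2^{-s+o(n)}$. There are at most $2^n\sum_{t\le\delta_1n}\binom nt$ such pairs, so they contribute $e^{-\Omega(n)}$ if $\delta_1$ is small enough.

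Now let $s,t\ge\delta_1n$, and use \eqref{eq:pair} with the indicator weights. For $v\in S$ and bounded $\alpha_S$, the central limit theorem gives
\[
m_v=e^{2\alpha_S^2s/n}\big(P_q((1+q)\alpha_S-h)+o(1)\big).
\]
Hence $\cE_S=n\Psi_q((1+q)\alpha_S)+o(n)$, and similarly for $T$. The bound $m_v\le e^{2\alpha_S^2s/n}$ holds for all $\alpha_S$, and it disposes of large values.

The law of $Y_v$ is its original symmetric binomial law multiplied by a non-increasing function of $|Y_v|$. Such a reweighting can only decrease $\E\cosh(\theta Y_v)$. By the Chernoff bound, each of $\sum_SY_v$ and $\sum_TY_v$ therefore equals $y$ with probability at most $e^{-y^2/(2st)}$. So \eqref{eq:pst} gives $\Xi_y=O(n)e^{-y^2/(2st)}$.

At most $e^{n(2\log2-I(q))}$ pairs have overlap $q$. Lemma~\ref{lem:ineq} and compactness now show that, for any fixed $\delta>0$, we may restrict \eqref{eq:pair} to
\begin{equation}\label{eq:near}
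|q|,\ |\alpha_S-a|,\ |\alpha_T-a|,\ |y|/n^{3/2}\le\delta .
\end{equation}
We take $\delta$ small, assume \eqref{eq:near}, and return to the true weights.

\subsection{The contribution of one vertex}
Fix $v\in S$, and put $N=n-1$ and $\epsilon=|q|+n^{-1/2}$. For $\xi\in\{\pm1\}^N$ with sum $x$, let $f(\xi)=w_v(x)e^{\alpha_Sx/\sqrt n}$, and define $\tilde f$ from $\tilde w_v$ in the same way. Then $m_v=\E[f(\xi)\tilde f(\eta\xi)]$, where $\xi$ is uniform, the product $\eta\xi$ is coordinatewise, and $\eta$ is a sign vector with sum $nq-1$. Both functions are symmetric, so their Fourier expansions give
\[
m_v=\sum_{i=0}^N\kappa_iA_i\tilde A_i,\qquad A_i=\binom Ni^{1/2}\E[f(\xi)\xi_1\cdots\xi_i],
\]
where $\kappa_i$ is the average of $\prod_{l\in I}\eta_l$ over the sets $I$ of size $i$. By Parseval's identity, $\sum_iA_i^2=O(1)$, and likewise for $\tilde A_i$.

We have $|\kappa_{N-i}|=|\kappa_i|$ and $(N-i)\kappa_{i+1}=N\kappa_1\kappa_i-i\kappa_{i-1}$. Hence
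\[
\kappa_1=q-\frac1n+O(\epsilon^3),\qquad\kappa_2=q^2-\frac1n+O(\epsilon^3),\qquad\kappa_3,\kappa_4=O(\epsilon^3).
\]
The recurrence also gives $|\kappa_{i+1}|\le\max(|\kappa_i|,|\kappa_{i-1}|)$ for $i\le N/3$. For $N/3\le i\le2N/3$, choose at least $N/3$ disjoint pairs of coordinates on which $\eta$ has opposite signs. The sets $I$ that split some pair cancel. Comparison with a binomial random set bounds the proportion of the others by $(N+1)(5/9)^{N/3}$. Thus $\kappa_i=O(\epsilon^3)$ for all $3\le i\le N-3$.

With $\psi_v$ as in Section~\ref{sec:one}, evaluated at $\alpha_S$, the lowest coefficients are
\[
A_0=e^{\psi_v},\qquad\frac{A_1}{A_0}=\psi_v'+O(1/n),\qquad\frac{A_2}{A_0}=\frac{\psi_v''+\psi_v'^2-1}{\sqrt2}+O(1/n).
\]
The three highest coefficients are alternating sums, since $\xi_1\cdots\xi_N=\pm(-1)^j$, and they are $O(n^{-1/2})$. So the terms $i=N-1,N-2$ are $O(\epsilon^3)$. The term $i=N$ is $O(1/n)$, and here the parity weight matters. By \eqref{eq:alt} and \eqref{eq:w},
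\[
\frac{A_N}{A_0}=\pm\frac{r(\alpha_S-h)-a+o(1)}{\sqrt n},
\]
so this term is $o(1/n)$ when $\alpha_S\to a$.

Let $\bar\psi$ be the average of the two functions $\psi_v$ given by $\sigma_v=\pm1$, with $p=1$ and $K=0$. These two functions and their derivatives differ by $O(n^{-1/2})$, and changing $K$ alters them by $O(1/n)$. Put $B=(\bar\psi''+\bar\psi'^2-1)/\sqrt2$. We take logarithms and sum over $S$, using \eqref{eq:shift} and the fact that $\sigma$ and $\tau$ have sum $O(1)$ on $S$. This gives
\begin{equation}\label{eq:summ}
\sum_{v\in S}\log m_v=s\Big(2\bar\psi+\Big(q-\frac1n\Big)\bar\psi'^2+\Big(q^2-\frac1n\Big)B^2-\frac{q^2}2\bar\psi'^4\Big)+a(K+K')+O(n\epsilon^3)+O(1),
\end{equation}
where the last error is $o(1)$ when $q\to0$ and $\alpha_S\to a$.

Let $\alpha_n=a+o(1)$ maximise $n\bar\psi(\alpha)-(n-1)\alpha^2$, and let $f_n$ be the maximum. By Lemma~\ref{lem:mixture} and \eqref{eq:shift},
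\begin{equation}\label{eq:EW}
\E W_K(\sigma)=(C_0+o(1))e^{f_n+2aK}.
\end{equation}
Write $q=z/\sqrt n$ and $\alpha_S=\alpha_n+u_S/\sqrt n$, and similarly for $T$. At $\alpha_n$ we have $\bar\psi'\to2a$, $\bar\psi''\to1-c$ and $B^2\to B_0^2=(4a^2-c)^2/2$. Also $s=n(1+q)/2$ and $4s(s-1)/n=n(1+q)^2-2(1+q)$. Taylor expansion of \eqref{eq:summ} gives, up to an error described below,
\[
\cE_S=f_n+a(K+K')+nq\Upsilon_n-a^2-\frac{B_0^2}2-\frac{1+c}2u_S^2-2ac\,zu_S+\Big(a^2+\frac{B_0^2}2-4a^4\Big)z^2 ,
\]
where $\Upsilon_n=\bar\psi(\alpha_n)+\bar\psi'(\alpha_n)^2/2-2\alpha_n^2$. The formula for $T$ has $-q$ in place of $q$, so $\Upsilon_n$ cancels and
\begin{equation}\label{eq:exponent}
\cE_S+\cE_T=2f_n+2a(K+K')-2a^2-B_0^2+\mathcal Q+\mathrm{err},
\end{equation}
where
\[
\mathcal Q=-\frac{1+c}2(u_S^2+u_T^2)-2ac\,z(u_S-u_T)+\Big(2a^2-4a^2c+\frac{c^2}2\Big)z^2 .
\]
The error is $o(1)$ for bounded $z,u_S,u_T$, and it is $O(1)+O(\delta)(z^2+u_S^2+u_T^2)$ throughout \eqref{eq:near}.

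\subsection{The edges between $S$ and $T$}
We next estimate $\Xi_y$. Under $\Pr_\alpha$, the vectors $(X_v,Y_v)/\sqrt n$ have uniformly bounded exponential moments. As $q\to0$ and $\alpha\to(a,a)$, the variables $(X_v\pm Y_v)/\sqrt n$ converge to independent copies of $N(a,1)$ conditioned to exceed $h$. So $X_v/\sqrt n$ and $Y_v/\sqrt n$ have limiting means $2a$ and $0$, and both have limiting variance $\nu/2$.

If $K=K'$, then the symmetry $Y\mapsto-Y$ shows that $\E Y_v=0$ when $w_v=\tilde w_v$. It also shows that the two kinds of vertices with $w_v\ne\tilde w_v$ have opposite means, and these kinds are equally numerous up to $O(1)$. Changing $K$ alters each mean by $O(n^{-1/2})$. Hence we can split each of $S$ and $T$ into two nearly equal halves, on each of which the sum of the $Y_v$ has mean $O(\sqrt n)$.

The law of $(X_v,Y_v)$ dominates a constant multiple of the uniform law on a lattice box with sides of order $\sqrt n$. Therefore, for $|\theta|\le\pi/2$,
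\begin{equation}\label{eq:cf}
|\E e^{i\theta Y_v}|\le1-\Omega(\min(1,n\theta^2)),\qquad|\E\, e^{i\pi X_v/2}e^{i\theta Y_v}|\le1-\Omega(1).
\end{equation}
By Fourier inversion, the sum of the $Y_v$ over either half takes each value with probability $O(1/n)$. If $\sum_SY_v=y$, then one half has sum at least $|y|/2$ in absolute value. For small $\delta$, each half has variance close to $\nu st/2$, and $4\nu<2$. The Chernoff bound for that half, together with the pointwise bound for the other, gives
\[
\Pr_\alpha\Big(\sum_{v\in S}Y_v=y\Big)=O(1/n)\,e^{-y^2/(2st)} .
\]
The same holds for $T$, so by \eqref{eq:pst},
\begin{equation}\label{eq:Xi}
\Xi_y=O(1/n)\,e^{-y^2/(2st)},\qquad\sum_y\Xi_y=O(1).
\end{equation}

Now let $z,u_S,u_T$ be bounded. Fourier inversion and \eqref{eq:cf} give a local limit theorem: for $y=O(n)$ of the right parity, the probability that $\sum_SY_v=y$ and $X_S$ satisfies its congruence is
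\[
\frac12\cdot\frac{2+o(1)}{\sqrt{2\pi\nu st}}\,e^{-y^2/(2\nu st)} .
\]
The same holds for $T$. By Bernstein's inequality, outside an event of probability $n^{-\omega(1)}$, both bisections are regular and $\mathcal R=\mathcal R_0+o(1)$, where
\[
\mathcal R_0=\frac12-\frac{\nu^2}2+\frac{16a^4}3-\frac{c^2}2 .
\]
Summing over $y$, with \eqref{eq:Xi} controlling the tails, we obtain
\begin{equation}\label{eq:Xilim}
\sum_y\Xi_y\to\frac{e^{\mathcal R_0}}4\int\frac{\varphi(x/\sqrt\nu)^2}{\nu\,\varphi(x)}\,dx=\frac{e^{\mathcal R_0}}{4\sqrt{1-c^2}} .
\end{equation}

\subsection{Evaluating the integral}
Completing squares gives
\[
\iint e^{\mathcal Q}\,du_S\,du_T=\frac{2\pi}{1+c}\,e^{\beta z^2},\qquad\beta=2a^2-4a^2c+\frac{c^2}2+\frac{4a^2c^2}{1+c},
\]
and direct expansion shows that
\[
1-2\beta=\frac{(1-c)\big((1+c)^2-4a^2\big)}{1+c}>0 .
\]
In particular $\mathcal Q-z^2/2$ is negative definite. For uniformly random $\tau$, the variable $z$ is a rescaled hypergeometric variable. It converges to a standard Gaussian, and its point probabilities in the range \eqref{eq:near} are $O(n^{-1/2}e^{-z^2/2})$. For small $\delta$, the estimates \eqref{eq:exponent} and \eqref{eq:Xi} therefore justify dominated convergence in \eqref{eq:pair}. Using \eqref{eq:EW} and \eqref{eq:Xilim}, we conclude that
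\[
\frac{\sum_{\sigma\ne\tau}\E[W_K(\sigma)W_{K'}(\tau)]}{\E L_K\,\E L_{K'}}\to\frac{\exp(\mathcal R_0-2a^2-B_0^2)}{C_0^2(1+c)\sqrt{(1-c^2)(1-2\beta)}}=\frac{\exp(-2a^2-(2a^2-c)^2)}{(1-c)\sqrt{(1+c)^2-4a^2}} .
\]
By \eqref{eq:Pi}, this limit is $\Pi$.

For \eqref{eq:marked}, take $K=1$ and $K'=0$, and fix $v$. The event that $j_v(\sigma)=j$ and $j_v(\tau)=0$ prescribes $(X_v,Y_v)$, with $Y_v=O(1)$, and it has $\Pr_\alpha$-probability $O(n^{j/2-1})$. The proof of \eqref{eq:Xi} is unaffected by conditioning on this event. Summing over $v$ gives \eqref{eq:marked}, and completes the proof of Lemma~\ref{lem:second}. \qed

\section{The Poisson limit}\label{sec:poisson}

\begin{proof}[Proof of Lemma~\ref{lem:stein}]
A \emph{move} from $G$ to $G'$ consists of a solution $\sigma$ of $G$, a vertex $v\in\cT_\sigma$, and a vertex $u\notin\cT_\sigma$ with $\sigma_u\sigma_vJ_{uv}=1$; the graph $G'$ is obtained by toggling $uv$. This lowers the slacks of $u$ and $v$ by one. Seen from $G'$, a move is therefore a near-solution $\sigma$, its vertex $v$ of slack $-1$, and any vertex $u$ with $\sigma_u\sigma_vJ'_{uv}=-1$, where $J'$ is the matrix of $G'$.

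Give each move the mass $2^{-\binom n2}/(an^{3/2})$. Let $\rho(G)$ and $\rho'(G)$ be the numbers of moves from $G$ and to $G$, divided by $an^{3/2}$. These are the densities, with respect to $\GG(n,1/2)$, of the first and second graph of a move. In both descriptions $x_v=O(\sqrt n)$, so
\[
\rho=\sum_{\sigma\text{ a solution}}\frac{|\cT_\sigma|\big(n/2+O(\sqrt n+|\cT_\sigma|)\big)}{an^{3/2}},\qquad\rho'=(1+o(1))\frac{Z^-}{2a\sqrt n} .
\]
Lemma~\ref{lem:first} gives $\E|\rho-Z|\to0$. By Proposition~\ref{prop:L2}(3), both densities are uniformly integrable. Hence, if a property holds with high probability in $\GG(n,1/2)$, then the moves for which it fails in $G$ or in $G'$ have total mass $o(1)$.

By Lemma~\ref{lem:first}, \eqref{eq:marked} and Markov's inequality, the following hold with high probability.
\begin{itemize}
\item All solutions and near-solutions are regular, and every solution $\tau$ has $|\cT_\tau|\le2\sqrt n$.
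\item We have $U\ge1/\log n$, $Z\le\log n$ and $Z^-\le\sqrt n\log n$.
\item There are at most $\log^3n$ triples $(\sigma,\tau,v)$ of distinct solutions with $v\in\cT_\sigma\cap\cT_\tau$.
\item There are at most $\log^3n$ pairs of a near-solution $\sigma$ and a solution $\tau$ such that the vertex of slack $-1$ in $\sigma$ lies in $\cT_\tau$.
\end{itemize}
If a move destroys a solution $\tau\ne\sigma$, then $u$ or $v$ lies in $\cT_\tau$ in $G$. When $G$ has the listed properties, only $O(n\log^3n)$ moves from $G$ do this. If a move creates a solution $\tau$, then $u$ or $v$ lies in $\cT_\tau$ in $G'$. When $G'$ has the listed properties, only $O(n\log^3n)$ moves to $G'$ do this. Both counts are $o(n^{3/2})$.

So, apart from moves of total mass $o(1)$, we have $Z(G')=Z(G)-1$. By Proposition~\ref{prop:L2}(1), we may also assume that $\Lambda_n(G')=\Lambda_n(G)+o(1)$. Integrating $\one(Z(G)=z+1)g(\Lambda_n(G))$ over all moves now gives
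\[
\E[\rho\,\one(Z=z+1)g(\Lambda_n)]=\E[\rho'\,\one(Z=z)g(\Lambda_n)]+o(1),
\]
and the lemma follows from our formulae for $\rho$ and $\rho'$.
\end{proof}

\appendix

\section{The Gaussian inequality}\label{app}

We prove Lemma~\ref{lem:ineq}. The function defining $b$ is about $-0.00026$ at $0.278$ and about $0.00023$ at $0.2785$. From this and the values of $\varphi$ and $\Phi$, we obtain all the numerical input that we need:
\begin{gather*}
0.278<b<0.2785,\qquad0.396<a^2<0.3966,\qquad0.174<ab<0.176,\\
0.6094<\Phi(b)<0.6097,\qquad\Phi(3b)>0.7978 .
\end{gather*}
The case $q=0$ is the fact that $\psi(\alpha)-\alpha^2$ has its unique maximum $-\log2$ at $a$. By symmetry, we may assume that $0<q<1$.

\subsection{Reduction to one variable}
Put $R(\rho)=P_\rho(b)/\Phi(b)^2$ and $F(x)=\Phi(bx)/\Phi(b)$. The derivative of $P_\rho(b)$ in $\rho$ is the bivariate density at $(b,b)$, so
\begin{equation}\label{eq:R}
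R(0)=1,\qquad R(1)=\frac1{\Phi(b)},\qquad R'(\rho)=\frac{a^2e^{b^2\rho/(1+\rho)}}{\sqrt{1-\rho^2}} .
\end{equation}
Let $u=\sqrt{(1-q)/(1+q)}$, so that $(1+q)u=(1-q)/u=\sqrt{1-q^2}$, and define
\[
d_+=\frac{(1+q)F(u)}{R(q)},\qquad d_-=\frac{(1-q)F(1/u)}{R(-q)} .
\]
Since $P_q'(y)=2\varphi(y)\Phi(yu)$, and likewise for $-q$, we have $\Psi_{\pm q}'(a)=a(d_\pm-1)$. By Pr\'ekopa's theorem~\cite{Pre}, $P_\rho$ is log-concave. Hence $\Psi_\rho''\le-1$ and $\Psi_\rho\le\Psi_\rho(a)+\Psi_\rho'(a)^2/2$. Using $\log(2\Phi(b))=a^2/2$, we see that it suffices to prove
\begin{equation}\label{eq:goal}
\mathcal K+\frac{a^2}2\big((d_+-1)^2+(1-d_-)^2\big)<0,\qquad\text{where}\quad\mathcal K=\sum_\pm\frac{1\pm q}2\log\frac{R(\pm q)}{1\pm q} .
\end{equation}

The function $F$ is concave on $[0,\infty)$, with $F(0)=1/(2\Phi(b))$, $F(1)=1$, $F'(1)=ab$ and $F(3)>1.308$. Its tangent at $1$ and its chord over $[0,1]$ give
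\[
1+\Big(\frac1{\Phi(b)}-1\Big)q\le(1+q)F(u)\le1+(1-ab)q,\qquad(1-q)F(1/u)\le1-(1-ab)q .
\]
By \eqref{eq:R}, $R$ is convex on $[0,1]$, so $1+a^2q\le R(q)\le1+(1/\Phi(b)-1)q$. Also $R(-q)\ge1-a^2\arcsin q\ge1-0.63q$. Therefore
\begin{equation}\label{eq:d}
0\le d_+-1\le\frac{0.43q}{1+0.39q},\qquad d_-\le1 .
\end{equation}

\subsection{The range $q\le4/5$}
For $0\le x\le4/5$ we have $x^2/2-b^2x/(1-x)\ge-0.0122$. Indeed, $b^2<0.078$, and $x/(1-x)$ is at most $2x$ for $x\le1/2$ and at most $x^2/0.16$ for $1/2\le x\le4/5$. Hence $R'(-x)\ge0.39$ in this range, and
\begin{equation}\label{eq:Rminus}
R(-q)\le1-0.39q .
\end{equation}
Here $1/u\le3$ and $\sqrt{1-q^2}\ge1-q/2$. The chord of $F$ over $[1,3]$ has slope greater than $0.15$, so $(1-q)F(1/u)\ge1-0.925q$. Thus $1-d_-\le0.535q/(1-0.39q)$. Together with \eqref{eq:d}, this bounds the second term of \eqref{eq:goal} by $q^2$ times
\[
0.1983\Big(\frac{0.43^2}{(1+0.39q)^2}+\frac{0.535^2}{(1-0.39q)^2}\Big)\le0.094+0.06q .
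\]
The last inequality holds at $q=0$ and $q=4/5$, and hence in between by convexity.

Let $R_e$ and $R_o$ be the even and odd parts of $R$. By \eqref{eq:R}, for $0\le x<1$,
\[
0\le R_o'(x)\le\frac{a^2\cosh(b^2/2)}{\sqrt{1-x^2}},\qquad0\le R_e'(x)\le\frac{a^2b^2e^{b^2/2}x}{(1-x^2)^{3/2}} .
\]
Integrating, and using $q\le4/5$, we find that
\[
R_o(q)\le0.397\arcsin q\le0.461q,\qquad 0\le R_e(q)-1\le0.032\Big(\frac1{\sqrt{1-q^2}}-1\Big)\le0.034q^2 .
\]
Put $q'=R_o(q)/R_e(q)\le0.461q$. Since $R(\pm q)=R_e(q)(1\pm q')$,
\[
\mathcal K=\log R_e(q)-\int_{q'}^q\frac{q-x}{1-x^2}\,dx\le0.034q^2-\int_{0.461q}^q(q-x)(1+x^2)\,dx\le-0.111q^2-0.061q^4 .
\]
The left side of \eqref{eq:goal} is therefore at most $q^2(-0.017+0.06q-0.061q^2)$. This is negative, because the quadratic has negative discriminant.

\subsection{The range $q>4/5$}
Write $q=1-2\eps$ with $0<\eps<1/10$. Then $2\sqrt\eps\le\arccos q\le2.036\sqrt\eps$. Integrating \eqref{eq:R} from $q$ to $1$ gives
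\[
1-0.52\sqrt\eps\le\Phi(b)R(q)\le1-0.48\sqrt\eps .
\]
Also $2\Phi(bu)\le1+0.223u$ and $(1-\eps)u\le\sqrt\eps$, so
\[
d_+\le\frac{1-\eps+0.223\sqrt\eps}{1-0.52\sqrt\eps}\le1+0.743\sqrt\eps .
\]
By \eqref{eq:Rminus} and monotonicity, $R(-q)\le0.688$. As $F(1/u)\ge F(3)$, we get $d_-\ge3.8\eps$. In view of \eqref{eq:d}, the second term of \eqref{eq:goal} is at most
\[
0.11\eps+\frac{a^2}2(1-3.8\eps)^2\le\frac{a^2}2-1.108\eps .
\]
We use $\log(1-x)\le-x-x^2/2$ and $-(1-\eps)\log(1-\eps)\le\eps$ to bound the two terms of $\mathcal K$:
\begin{align*}
(1-\eps)\log\frac{R(q)}{2(1-\eps)}&\le-(1-\eps)\Big(\frac{a^2}2+0.48\sqrt\eps+0.115\eps\Big)+\eps\le-\frac{a^2}2-0.48\sqrt\eps+1.25\eps,\\
\eps\log\frac{R(-q)}{2\eps}&\le\eps\log\frac1\eps-1.067\eps .
\end{align*}
With $y=\eps^{-1/2}$, the left side of \eqref{eq:goal} is thus at most $\eps(2\log y-0.48y-0.925)$. The maximum of $2\log y-0.48y$ is $2\log(25/6)-2<0.855$, so this is negative. Lemma~\ref{lem:ineq} follows. \qed

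\end{document}
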